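\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}

\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{defin}{Definition}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\vol}{\operatorname{vol}}

\title{Almost all cycle lengths of one parity in graphs of large minimum degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In 1999 Jacobson and Lehel asked for the minimum number of cycle lengths in a $k$-regular Hamiltonian graph on $n$ vertices. We show that the answer is $(1/2-O(k^{-1/2}))n$ for all even $n$ and $k\le n/2$, which settles the question asymptotically as $k\to\infty$. More generally, we prove that an $n$-vertex graph with minimum degree at least $k$ and a cycle of length $L$ has a cycle of every length $\ell\equiv L\pmod 2$ with $Cn/\sqrt k\le \ell\le L-Cn/\sqrt k$, where $C$ is an absolute constant.
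\end{abstract}

\section{Introduction}

The \emph{cycle spectrum} $\LL(G)$ of a graph $G$ is the set of lengths of its cycles. Bondy \cite{Bondy} proved that an $n$-vertex Hamiltonian graph with minimum degree at least $n/2$ has cycles of all lengths from $3$ to $n$, unless it is $K_{n/2,n/2}$. How much of the spectrum survives when the degrees are much smaller?

In 1999 Jacobson and Lehel (see \cite{BGS}) asked for the value of the following function.

\begin{defin}
Let $s(n,k)$ be the minimum of $|\LL(G)|$ over all $k$-regular Hamiltonian graphs $G$ on $n$ vertices.
\end{defin}

They observed that one can delete an edge from each of $n/2k$ copies of $K_{k,k}$ and join the copies in a ring. The cycle lengths of the resulting graph are the even numbers in $[4,2k]\cup[2n/k,n]$. They conjectured that $s(n,k)$ is linear in $n$ for $k\ge3$, and Verstra\"ete \cite{Ver} proposed the same for graphs of minimum degree at least $3$. For a long time the best lower bounds were of order $\sqrt n$ (see \cite{MPRRW}). Buci\'c, Gishboliner and Sudakov \cite{BGS} then proved the bound $n^{1-o(1)}$; see \cite{WYYZ} for a recent account. These results neither give a leading constant nor say which lengths occur.

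For dense graphs much more is known. Gould, Haxell and Scott \cite{GHS} showed that for every $c>0$ there is $K$ such that a large graph with minimum degree at least $cn$ and a cycle of length $L$ has all cycle lengths in $[K,L-K]$ of the same parity as $L$. For sparse graphs, Liu and Montgomery \cite{LM} proved that large average degree forces all even lengths in some interval $[\log^8\ell,\ell]$, but $\ell$ is not guaranteed to be comparable to the length of a longest cycle.

We prove that the phenomenon found by Gould, Haxell and Scott already appears when the minimum degree is a large constant.

\begin{thm}\label{thm:main}
There is an absolute constant $C$ with the following property. Let $G$ be an $n$-vertex graph with minimum degree at least $k$ that has a cycle of length $L$. Then $\ell\in\LL(G)$ for every integer $\ell\equiv L\pmod2$ with
$$
\frac{Cn}{\sqrt k}\le \ell\le L-\frac{Cn}{\sqrt k}.
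$$
\end{thm}

This answers the question of Jacobson and Lehel asymptotically.

\begin{cor}\label{cor:JL}
Every $n$-vertex Hamiltonian graph $G$ with minimum degree at least $k$ has at least $(1/2-O(k^{-1/2}))n$ cycle lengths. If $n$ is even and $G$ is not bipartite, it has at least $(3/4-O(k^{-1/2}))n$. For even $n$ and $2\le k\le n/2$,
$$
s(n,k)=\left(\tfrac12-O(k^{-1/2})\right)n.
$$
\end{cor}

Theorem \ref{thm:main} says nothing for small $k$, and for linear $k$ the error term in \cite{GHS} is better. The ring above shows that $Cn/\sqrt k$ cannot be replaced by $o(n/k)$ when $k=o(\sqrt n)$. We do not know whether $O(n/k)$ suffices, or whether the ring is extremal for fixed $k$.

Our starting point is the method used by Alon and Krivelevich \cite{AK} to find sparse pancyclic subgraphs of random graphs, which develops a construction described in \cite{GKW}. They place independent shortcuts of geometrically growing sizes on a small part of a cycle, so that these encode an interval of lengths, and then translate the interval by coarse changes to the rest of the cycle. We follow the same plan. An arbitrary graph need not contain a shortcut of any prescribed length, so each of their binary digits is replaced by a family of shortcuts, and sumset inequalities take the place of binary expansion. Adding up path lengths from different parts of a cycle is also central in \cite{BGS}.

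\paragraph*{Paper structure} Section \ref{sec:prelim} fixes notation and collects the additive tools. Section \ref{sec:outline} describes the systems of shortcuts that we use and divides the argument into five steps, which are carried out in Section \ref{sec:steps}. Theorem \ref{thm:main} and Corollary \ref{cor:JL} are deduced in Section \ref{sec:main}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Definitions and notation}

Throughout, $G$ is an $n$-vertex graph with minimum degree at least $k$. We may assume that $k$ exceeds any given absolute constant, since Theorem \ref{thm:main} is vacuous for $k<C^2$. For each vertex $v$ we fix $k$ neighbours $w$, and call the ordered pairs $(v,w)$ \emph{arcs}. Thus every vertex is the tail of exactly $k$ arcs.

We write $|P|$ for the number of edges of a path or cycle $P$. The vertices of a path are identified with their positions on it, increasing from left to right, and $P[a,b]$ is the subpath between $a$ and $b$.

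Suppose that $M$ vertices of a path are numbered $0,\dots,M-1$ from left to right, and that $T\le M$ is a power of two. The \emph{$T$-partition} of the path for these vertices puts vertex $i$ in block $\lfloor iT/M\rfloor$. Every other vertex joins the block of the preceding numbered vertex, or the first block if there is none. Each block is a subpath with at most $2M/T$ numbered vertices, and the partitions refine one another as $T$ grows.

All sets of integers below are finite and non-empty. We write $rB$ for the $r$-fold sumset of $B$, and put
$$
\sigma(B)=|13B-13B|.
$$

\begin{defin}
Let $0<\gamma<1$ and $M>0$. A set $\Lambda\subseteq\mathbb Z$ is \emph{$(\gamma,M)$-rich} if there is $J\ge0$ such that $|\Lambda|\ge\gamma^{J+1}M$, and $\Lambda$ contains a translate of a sumset $B_1+\dots+B_J$ with $\sigma(B_j)\ge\gamma^jM$ for all $j$.
\end{defin}

This property is preserved when $\gamma$ or $M$ is decreased.

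\subsection{Auxiliary results}

\begin{theorem}[Pl\"unnecke--Ruzsa, see \cite{TV}]\label{thm:PR}
If $A,B\subseteq\mathbb Z$ and $|A+B|\le K|A|$, then $|rB-r'B|\le K^{r+r'}|A|$ for all positive integers $r,r'$.
\end{theorem}

\begin{theorem}[Lev \cite{Lev}]\label{thm:lev}
Let $d\ge1$, $\nu\ge3$ and $u\ge2\lceil(d-1)/(\nu-2)\rceil$ be integers. Suppose that each of $S_1,\dots,S_u\subseteq\mathbb Z$ has at least $\nu$ elements, lies in an interval of $d+1$ integers, and lies in no arithmetic progression with difference greater than $1$. Then $S_1+\dots+S_u$ contains $u(\nu-1)+1$ consecutive integers.
\end{theorem}

The following lemma is our substitute for binary expansion. The loss in it does not depend on the number of summands.

\begin{lemma}\label{lem:sum}
Let $0<\gamma<1$ and $M>0$.
\begin{enumerate}
\item If $|A|\ge\gamma^{J+1}M$ and $\sigma(B_j)\ge\gamma^jM$ for $1\le j\le J$, then $|A+B_1+\dots+B_J|\ge\gamma^{26}M$.
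\item If $\Lambda$ and $\Lambda'$ are $(\gamma,M)$-rich, then $|\Lambda+\Lambda'|\ge\gamma^{26}M$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $A_{J+1}=A$ and $A_j=A_{j+1}+B_j$. Theorem \ref{thm:PR} gives $|A_j|\ge|A_{j+1}|^{25/26}\sigma(B_j)^{1/26}$. Since $\frac{25}{26}(j+26)+\frac{j}{26}=j+25$, downward induction yields $|A_j|\ge\gamma^{j+25}M$. This proves the first part.

For the second part, let $J$ and $J'$ witness that $\Lambda$ and $\Lambda'$ are rich, say with $J\le J'$. Apply the first part to $A=\Lambda$ and the first $J$ summands belonging to $\Lambda'$.
\end{proof}

\section{The systems of shortcuts}\label{sec:outline}

\begin{defin}
A \emph{piece} is a pair $(Q,W)$, where $Q$ is a path in $G$ and $W\subseteq V(G)\setminus V(Q)$. Its vertex set is $V(Q)\cup W$. Its set of \emph{gains} is
$$
\Lambda(Q,W)=\{|Q|-|Q'| : Q'\text{ is a path in }G[V(Q)\cup W]\text{ with the same ends as }Q\}.
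$$
Pieces $(Q_i,W_i)$ are \emph{independent} on a path or cycle $P$ if their vertex sets are pairwise disjoint, every $Q_i$ is a subpath of $P$, and every $W_i$ avoids $P$.
\end{defin}

Note that $0$ is always a gain. Independent pieces can be rerouted simultaneously, and their gains add up. We often use this inside a piece. If $Q'$ is as in the definition, and some pieces inside $V(Q)\cup W$ are independent on $Q'$, then $\Lambda(Q,W)$ contains a translate of the sum of their sets of gains.

A \emph{shortcut} in $(Q,W)$ joins two vertices $a<b$ of $Q$, either by an edge or by a path of length $2$ whose middle vertex is in $W$. Its \emph{span} is $b-a$. We need three kinds of pieces.

\begin{itemize}
\item In a \emph{claw piece} of size $N$, the set $W$ consists of two disjoint paths $Y,Z$ and $N$ further vertices $w_1,\dots,w_N$. Each $w_i$ has neighbours $a_i\in Q$, $b_i\in Y$ and $c_i\in Z$, and these $3N$ neighbours are distinct.
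\item In a \emph{star piece}, $W$ is the set of centres of a non-empty family of vertex-disjoint stars whose leaves are on $Q$. Each star has at least $10$ leaves, any two of which are at distance at least $3$ on $Q$.
\item In a \emph{dense piece}, $W=\emptyset$ and at least $k|V(Q)|/10$ arcs have both ends on $Q$.
\end{itemize}

The argument has the following steps.

\begin{enumerate}
\item Many shortcuts make $\sigma(\Lambda)$ large, regardless of their spans and positions.
\item By splitting a piece into independent pieces of geometrically decreasing sizes, we show that the gains of a star piece form a rich set.
\item We show how to create many independent star pieces. When the intended centres lie on the cycle, they must first be moved off it.
\item We treat dense pieces, and deduce that a small change to any long cycle produces independent pieces on $O(n/\sqrt k)$ vertices that encode more than $600n/k$ consecutive even gains.
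\item We shorten the cycle outside these pieces, by even amounts no larger than the encoded interval. This moves the interval over the desired length.
\end{enumerate}

\section{Finding the shortcuts in $G$}\label{sec:steps}

\subsection*{Step 1}

The next proof uses a chain of overlapping shortcuts, similar to the vines of \cite{BL}.

\begin{lemma}\label{lem:spread}
Suppose that a piece with set of gains $\Lambda$ has $M$ shortcuts of span at least $3$ with distinct right ends. Suppose also that any two of them with the same middle vertex have the same left end. Then $\sigma(\Lambda)\ge M/3$.
\end{lemma}

\begin{proof}
Keep at least $M/3$ shortcuts whose right ends are congruent modulo $3$, order them by their right ends, and regard them as closed real intervals. Let $u_i$ be the measure of the union of the first $i$ intervals. Among the subfamilies of these $i$ shortcuts with the same union, choose one with the smallest total number $t_i$ of edges. We have $u_{i+1}\ge u_i+3$ and $t_{i+1}\le t_i+2$, so the numbers $u_i-t_i$ are distinct. Since $0\in\Lambda$, it suffices to write $2(u_i-t_i)$ as a signed sum of $13$ gains.

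Let the chosen subfamily consist of $[a_1,b_1],\dots,[a_p,b_p]$, ordered by left ends, where the $j$th shortcut has $\lambda_j$ edges. By minimality, the $a_j$ and the $b_j$ are strictly increasing, and $b_j<a_{j+2}$. In particular the middle vertices are distinct. Put
$$
g_j=b_j-a_j-\lambda_j,\qquad o_j=\max\{0,b_j-a_{j+1}\}\quad(j<p).
$$
Then $u_i-t_i=\sum g_j-\sum o_j$.

The sum of $g_j$ over any set of pairwise non-consecutive indices is a gain. Hence $2\sum g_j$ is a sum of four gains.

If $o_j>0$, we can take the shortcut from $a_j$ to $b_j$, walk backwards to $a_{j+1}$, and take the shortcut to $b_{j+1}$. This gains $g_j+g_{j+1}-2o_j$. Let $R$ be the set of indices with $o_j>0$ in one residue class modulo $3$. The corresponding changes occupy disjoint subpaths, so
$$
\sum_{j\in R}g_j,\qquad \sum_{j\in R}g_{j+1},\qquad \sum_{j\in R}(g_j+g_{j+1}-2o_j)
$$
are all gains. Thus $2\sum o_j$ is a signed sum of nine gains, as required.
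\end{proof}

\subsection*{Step 2}

\begin{lemma}\label{lem:claw}
There is an absolute constant $0<c_1<1$ such that a claw piece of size $N$ has at least $c_1N$ gains.
\end{lemma}

\begin{proof}
We first show that its set of gains satisfies $\sigma(\Lambda)\ge N/4$. We may assume $N\ge4$. Let $l$ be the index with the largest $a_l$. Among the other indices, let $j^-$ and $j^+$ have the smallest and the largest $b_j$. For each remaining index $i$ and each $j\in\{j^-,j^+\}$, we can replace $Q[a_i,a_l]$ by
$$
a_i,\ w_i,\ Y[b_i,b_j],\ w_j,\ Z[c_j,c_l],\ w_l,\ a_l .
$$
Up to terms independent of $i$, the two resulting paths have lengths $a_i+b_i$ and $a_i-b_i$. Since the $a_i$ are distinct, $\sigma(\Lambda)\ge|\Lambda+\Lambda|\ge N-3\ge N/4$.

Next suppose that $N\ge8$. Cut each of $Q,Y,Z$ into eight subpaths, each meeting at most $\lceil N/8\rceil$ claws. Some triple of subpaths carries at least $N/8^3$ claws. At least $N-3\lceil N/8\rceil\ge N/4$ claws avoid all three of these subpaths, so a disjoint triple carries at least $2^{-11}N$ claws. We obtain two independent claw pieces, each of size at least $2^{-11}N$.

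Set one of them aside and repeat with the other, until its size drops below $8$. If this takes $J$ rounds, then $2^{-13(J+1)}N\le1$. The set of gains $B_j$ of the $j$th piece set aside satisfies $\sigma(B_j)\ge2^{-13j}N$. Now apply Lemma \ref{lem:sum}(1) with $A=\{0\}$ and $\gamma=2^{-13}$.
\end{proof}

\begin{lemma}\label{lem:star}
There is an absolute constant $\gamma_1>0$ such that the set of gains $\Lambda$ of a star piece with $M$ leaves in total is $(\gamma_1,M)$-rich.
\end{lemma}

\begin{proof}
For $j\ge1$ put $T_j=2^{j+4}$. If $T_j\le M$, consider the $T_j$-partition for the leaves, and call a leaf \emph{repeated} if its block contains an earlier leaf of the same star. Call $j$ \emph{local} if $T_j\le M$, every star has at most $M/T_j$ leaves, and at least $M/2$ leaves are repeated. Let $J+1$ be the first index that is not local.

For $j=1,\dots,J$ we choose a block of the $T_j$-partition and a group of stars with at most $2M/T_j$ leaves in total. The previously chosen blocks and groups contain at most $\sum_i4M/T_i\le M/4$ leaves. So at least $M/4$ repeated leaves belong to none of them. Divide the unused stars into at most $T_j$ groups with at most $2M/T_j$ leaves each. Some block and some group share at least $M/(4T_j^2)$ of these repeated leaves, and we choose them.

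The chosen blocks, each with the centres of its group, are independent pieces. In each of them, take the shortcuts from the first leaf of a star in the block to its later leaves there. By Lemma \ref{lem:spread}, the $j$th set of gains satisfies
\begin{equation}\label{eq:starlocal}
\sigma(B_j)\ge M/(12T_j^2).
\end{equation}

Now put $T=T_{J+1}$. If $T>M$, then $|\Lambda|\ge1>M/T$. If some star has more than $M/T$ leaves, the shortcuts from its first leaf show that $|\Lambda|>M/T$. Otherwise there are more than $M/2$ pairs consisting of a star and a block that it meets. There are at most $M/10$ stars, so those meeting at most four blocks account for at most $4M/10$ pairs. Hence at least $M/(10T)$ stars meet five or more blocks, and some $N\ge M/(10T^6)$ stars meet the same five blocks $A_1,\dots,A_5$, listed from left to right.

Use one of these stars as a shortcut from $A_2$ to $A_5$. This takes $A_3$ and $A_4$ off the path, and the other stars give a claw piece of size $N-1$ on $A_1$. By Lemma \ref{lem:claw}, $|\Lambda|\ge\max\{1,c_1(N-1)\}\ge c_1N/2$. In all cases, therefore,
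$$
|\Lambda|\ge c_1M/(20T_{J+1}^6).
$$
Together with \eqref{eq:starlocal}, this proves the lemma for sufficiently small $\gamma_1$.
\end{proof}

\subsection*{Step 3}

We first extract star pieces from edges that leave a pair of paths.

\begin{lemma}\label{lem:many}
Let $X,Y$ be disjoint paths with at most $m$ vertices in total, where $Y$ may be empty. Let $F$ be a set of $e>0$ edges joining these paths to a set $W$ of other vertices. Suppose that $F$ covers at most $v$ vertices, and that each vertex of $X\cup Y$ is in at most $k$ edges of $F$. If $h$ is a positive integer and $e\ge1600hv$, then there are $h$ vertex-disjoint star pieces on subpaths of $X$ and $Y$, with centres in $W$. Each has at least $e/(128hk)$ leaves and at most $m/h$ vertices on its path.
\end{lemma}

\begin{proof}
Degrees and neighbours refer to $F$, and we discard the isolated vertices of $W$. Let $\Delta$ be the maximum degree on $X\cup Y$. Then $\Delta\le\min\{k,v\}$ and $e\le\Delta v$. Put $t=e/(8h)\ge200v$. Cutting greedily, we find $p$ disjoint subpaths, each meeting between $t$ and $2t$ edges, where $p\ge(e-2t)/(2t)\ge3h$.

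For $w\in W$ put $s(w)=10+\lfloor \deg(w)/\Delta\rfloor$, so that $\deg(w)\le\Delta s(w)\le11v$. We select stars one at a time. Call a subpath \emph{full} if it carries at least $t/(16\Delta)$ selected leaves. As long as an unused $w$ has at least $3s(w)$ unused neighbours on a subpath that is not full, select a star with centre $w$ and $s(w)$ leaves by taking every third of these neighbours.

The vertices of such a star meet at most $2\Delta s(w)$ edges. So the stars on one subpath meet at most $t/8+22v\le t/4$ edges, and all the stars together meet at most $pt/4$. When the process stops, on a subpath that is not full the number of edges meeting no star is at most
$$
\sum_{w}3s(w)\le30v+3e/\Delta\le33v\le t/4 .
$$
At least $3t/4$ of its edges therefore meet a star, and so at most $p/3$ subpaths are not full. Also, at most $p/3$ subpaths have more than $3m/p$ vertices. At least $p/3\ge h$ subpaths remain, and they give the required pieces.
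\end{proof}

The next lemma creates such edges. It keeps their ends on $X$ and releases their ends on $Y$. The direction matters, since in our applications only the degrees on $X$ are bounded.

\begin{lemma}\label{lem:free}
There is an absolute constant $0<c_2<1$ with the following property. Let $X,Y$ be disjoint paths, and let $H$ be a set of $e>0$ edges between them, covering at most $e/10^4$ vertices. Then $G[V(X)\cup V(Y)]$ contains disjoint paths $X',Y'$ such that
\begin{enumerate}
\item $X'$ and $Y'$ have the same ends and the same parities of length as $X$ and $Y$, respectively;
\item at least $c_2e$ edges of $H$ have their $X$-end on $X'\cup Y'$ and their $Y$-end off $X'\cup Y'$.
\end{enumerate}
\end{lemma}

\begin{proof}
Keep at least $e/4$ edges whose $X$-ends have positions of one parity and whose $Y$-ends have positions of one parity. Then repeatedly delete vertices of degree less than $1000$ from the graph they form. We obtain a graph $F$ with $f\ge e/8$ edges, minimum degree at least $1000$, and hence at most $f/500$ vertices. Degrees and neighbours now refer to $F$. For a subpath $I$ of $X$ or $Y$, let $\vol I$ be the number of edges of $F$ that meet the \emph{interior} of $I$.

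For a vertex $u$ of $F$, let $K(u)$ be the subpath between its first and last neighbours. For an edge $xy$ with $x\in X$, let $I(xy)$ be the subpath of $X$ between the neighbours of $y$ immediately before and after $x$, if both exist. Define $J(xy)\subseteq Y$ symmetrically. Call $xy$ \emph{typical} if both subpaths are defined and
$$
\vol I(xy)\le\tfrac1{20}\vol K(y),\qquad \vol J(xy)\le\tfrac1{20}\vol K(x).
$$
For fixed $y$ we have $\sum_x\vol I(xy)\le2\vol K(y)$, and similarly for fixed $x$. So each vertex prevents at most $42$ of its edges from being typical, and at least $f/2$ edges are typical.

\medskip
\noindent\emph{The moves.} To every typical edge $xy$ we assign a rerouting, called its \emph{move}, and a \emph{size} $V$. Write $S=\vol K(y)$ and $S'=\vol K(x)$.

If $S'\ge S$, replace $I(xy)$ by the path of length $2$ through $y$, and $K(x)$ by the path of length $2$ through $x$. Put $V=S'$. The dropped vertices of $Y$ have total degree $S'-\deg(y)\ge0.95V$, while $\vol I(xy)\le V/20$.

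If $S'<S$, begin by replacing $K(y)$ by the path of length $2$ through $y$, and $J(xy)$ by the path of length $2$ through $x$. Both $\deg(x)$ and $\vol J(xy)$ are at most $S/20$. Hence there is a set $E$ of at least $S/5$ edges with the following two properties. Their $X$-ends are in the interior of $K(y)$, strictly on one side of $x$. Their $Y$-ends all precede, or all follow, the interior of $J(xy)$.

The interior of $K(y)$ contains at most $S/1000$ vertices of $F$, so each vertex of $Y$ is in at most $|E|/200$ edges of $E$. Five independent random edges of $E$ thus have distinct $Y$-ends with probability at least $1/2$. In that event, order them by their $Y$-ends. By the Erd\H{o}s--Szekeres theorem, three of them have weakly monotone $X$-ends. Averaging over the $60$ ordered triples, we find $x_1y_1,x_2y_2\in E$ such that
\begin{equation}\label{eq:between}
\text{at least $S/600$ edges join $X[x_1,x_2]$ to the interior of $Y[y_1,y_2]$.}
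\end{equation}
The path $X[x_1,x_2]$ has just been dropped, and $Y[y_1,y_2]$ shares no edge with $J(xy)$. So we can complete the move by replacing $Y[y_1,y_2]$ with $y_1,X[x_1,x_2],y_2$. Put $R=\vol Y[y_1,y_2]$ and $V=\max\{S,R\}$.

Say that a move has \emph{type B} if $S'<S$ and $R<2S$, and \emph{type A} otherwise. A move of type A drops vertices of $Y$ with total degree at least $0.9V$, and its subpath of $X$ has volume at most $V/2$. By \eqref{eq:between}, a move of type B by itself produces at least $V/1200$ edges as in the second assertion of the lemma.

Every move replaces two or three subpaths, each of even length and of volume at most $V$, by paths of even length. The interior vertices of the new paths are interior vertices of the replaced ones. Thus moves whose subpaths are edge-disjoint can be made simultaneously, and the first assertion then holds.

\medskip
\noindent\emph{Selecting the moves.} We use a Vitali-type argument. Fix a type shared by the moves of at least $f/4$ typical edges. Go through these moves in order of decreasing size, and select a move if its subpaths are edge-disjoint from those of the moves already selected. Let $\Sigma$ be the total size of the selected moves.

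For each selected move, of size $V$ say, mark the interior of every subpath of volume at most $V$ that shares an edge with one of its subpaths. The vertices marked in this way around one subpath have total degree at most $3V$. Hence at most $9\Sigma$ edges of $F$ have a marked end.

Let $xy$ be one of the edges under consideration. One of the subpaths of its move has its whole interior marked. So either $x$ or $y$ is marked, or this subpath is $Y[y_1,y_2]$. In the latter case \eqref{eq:between} shows that at least a $1/600$ fraction of the edges meeting the interior of $K(y)$ have a marked end. Among the interiors of all such paths $K(y)$, take a minimal family with the same union. It covers each vertex at most twice, so the union meets at most $2\cdot600\cdot9\Sigma$ edges, and $xy$ is one of them. Therefore $f/4\le10809\Sigma$.

Make all the selected moves. The number of edges as in the second assertion is at least $(0.9-0.5)\Sigma$ for type A, and at least $\Sigma/1200$ for type B. Since $f\ge e/8$, the lemma follows.
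\end{proof}

\subsection*{Step 4}

\begin{lemma}\label{lem:dense}
There is an absolute constant $\gamma_2>0$ such that the set of gains $\Lambda$ of a dense piece $(Q,\emptyset)$ with $M$ vertices is $(\gamma_2,M)$-rich.
\end{lemma}

\begin{proof}
For $j\ge1$ put $T_j=2^{j+7}$. Call $j$ \emph{local} if $T_j\le M$ and at least $kM/20$ arcs lie inside blocks of the $T_j$-partition for $V(Q)$. Let $J+1$ be the first index that is not local.

For $j=1,\dots,J$ we choose a block of the $T_j$-partition, disjoint from the earlier ones. The earlier blocks contain at most $\sum_i2M/T_i\le M/64$ vertices, and at most $4M$ arcs have span less than $3$. As $k$ is large, some new block contains at least $kM/(40T_j)$ arcs of span at least $3$, and we choose it. At least $M/(80T_j)$ of these arcs have distinct tails and point in the same direction. Lemma \ref{lem:spread}, applied to the block or its reverse, shows that its set of gains satisfies $\sigma(B_j)\ge M/(240T_j)$.

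Put $T=T_{J+1}$. It remains to prove that $|\Lambda|=\Omega(M/T^6)$, where all implied constants are absolute. This is trivial if $T>M$. Otherwise the number $e$ of arcs between different blocks is at least $kM/20$. Let $z$ be the number of pairs $(w,A)$, where $A$ is a block and $w\in V(Q)\setminus A$ receives an arc from $A$. Put $D=10^4/c_2$; we may assume $k\ge1000D$.

Suppose first that $z\ge e/(4D)$, so that $z\ge kM/(80D)\ge12M$. Choose one arc for each pair. Take a maximal family of vertex-disjoint stars, each formed by seven chosen arcs with a common head, and let $N$ be its size. Every vertex is in at most $k+T$ chosen arcs, and at most $6M$ chosen arcs avoid all the stars. So $z\le6M+8N(k+T)$, which gives $N=\Omega(M/T)$.

Each star has four leaves on one side of its centre. Hence there are blocks $A_0,\dots,A_4$, in this order along $Q$ or its reverse, and $N'=\Omega(M/T^6)$ stars with the centre in $A_0$ and a leaf in each of $A_1,\dots,A_4$. Take the one whose centre is farthest from $A_1$, and use its edge to $A_3$ as a shortcut. This takes $A_1$, $A_2$ and the other centres off the path. We obtain a claw piece of size $N'-1$ on $A_4$, and Lemma \ref{lem:claw} gives $|\Lambda|\ge c_1N'/2$.

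Suppose now that $z<e/(4D)$. Divide the $e$ arcs into at most $2T$ classes, according to their direction and the block of their tail. Let the $i$th class have $e_i$ arcs and cover $v_i$ vertices. Then $\sum v_i\le2M+z\le e/(2D)$, so some class has $e_i\ge Dv_i$ and $e_i\ge e/(4T)$. Let $X$ be the block of its tails, and let $Y$ be the part of $Q$ on the side of $X$ that contains its heads. Apply Lemma \ref{lem:free}, and then Lemma \ref{lem:many} with $h=2$. On the rerouted path we obtain two independent star pieces, each with at least $c_2e_i/(256k)=\Omega(M/T)$ leaves. Lemmas \ref{lem:star} and \ref{lem:sum}(2) give $|\Lambda|=\Omega(M/T)$.
\end{proof}

We can now pass from many gains to consecutive gains.

\begin{lemma}\label{lem:interval}
There are absolute constants $C_0\ge5$ and $c_3>0$ with the following property. Consider $h$ pieces, each of which is a star piece with at least $M$ leaves or a dense piece with at least $M$ vertices. Suppose that each of their paths has at most $r$ vertices, and that $h\ge C_0r/M$. Then the sum of their sets of gains contains at least $c_3hM$ consecutive even integers.
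\end{lemma}

\begin{proof}
First, $2$ is an integer combination of the gains of each piece. In a star piece, three leaves $a<b<c$ of one star give
$$
(c-a-2)-(b-a-2)-(c-b-2)=2.
$$
A dense piece spans more than twice as many edges as vertices. So it has an edge $a'b$, with $a'<b$, that is neither the longest edge to the right from $a'$ nor the longest edge to the left from $b$. Thus there are edges $ab$ and $a'b'$ with $a<a'<b<b'$. Using these two together gains $a'-a+b'-b-2$, and
$$
(b-a-1)+(b'-a'-1)-2(b-a'-1)-(a'-a+b'-b-2)=2.
$$

Let $\gamma=\min\{\gamma_1,\gamma_2\}$, and add the sets of gains in pairs. Each of the $\lfloor h/2\rfloor$ resulting sets lies in $[-2r,2r]$, contains $0$, and has greatest common divisor $1$ or $2$. It has at least $\nu=\max\{3,\lceil\gamma^{26}M\rceil\}$ elements, by Lemmas \ref{lem:star}, \ref{lem:dense} and \ref{lem:sum}(2), and because every piece has a non-zero gain. Some $u\ge h/5$ of these sets have the same greatest common divisor $g$.

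Divide these $u$ sets by $g$. Since $M\le r$ and $\nu-2\ge\gamma^{26}M/3$, Theorem \ref{thm:lev} applies if $C_0=130\gamma^{-26}$. Hence the sum of the undivided sets contains $u(\nu-1)+1$ consecutive multiples of $g$. These include at least $u(\nu-1)/2\ge\gamma^{26}hM/15$ consecutive even integers. In the remaining pieces we use the gain $0$.
\end{proof}

From now on, let
$$
q=\left\lceil\frac{600n}{k}\right\rceil\le\frac{601n}{k},\qquad m=\left\lceil\frac{C_1n}{\sqrt k}\right\rceil,\qquad C_2=40\lceil2C_0\rceil,
$$
where $C_1$ is sufficiently large in terms of $C_0$, $c_2$ and $c_3$. Note that $km^2\ge C_1^2n^2$ and $m/q\ge C_1/601$.

\begin{lemma}\label{lem:gadget}
Let $P$ be a cycle of length $p\ge C_2m$. Then there is a cycle $P'$ with $V(P')\subseteq V(P)$, $|P'|\ge p-4m$ and $|P'|\equiv p\pmod2$, and there are at most $m/q$ independent pieces on $P'$ such that
\begin{enumerate}
\item the union $U$ of their vertex sets has at most $C_2m$ vertices;
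\item at most $kp/4$ arcs go from $V(P)$ to $U$;
\item the sum of their sets of gains contains $q+1$ consecutive even integers.
\end{enumerate}
\end{lemma}

\begin{proof}
For a suitable $h$ we will find $4h$ independent pieces, and keep the $h$ of them that receive the fewest arcs from $V(P)$. This guarantees the second assertion.

Cut $P$ into at most $p/m$ blocks, each a subpath with between $m$ and $2m$ vertices. Each of the $kp$ arcs with its tail on $P$ stays in its block, leaves $P$, or goes to another block.

Suppose first that at least $kp/3$ arcs stay in their blocks. The blocks that are not dense pieces contain at most $kp/10$ arcs, and every block contains at most $2km$. So at least $p/(10m)\ge4h$ blocks are dense pieces, where $h=\lceil2C_0\rceil$. Take $P'=P$, and apply Lemma \ref{lem:interval} with $M=m$ and $r=2m$. We have $|U|\le2hm\le C_2m$. Since $C_1$ is large, also $h\le m/q$ and $c_3hm\ge q+1$.

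In the other two cases, put $C'=1536C_0/c_2$ and $h=\lceil C'n/m\rceil\le2C'n/m$. We first find a cycle $P'$ and a set $F$ of arcs leaving it, covering at most $v$ vertices, such that
\begin{equation}\label{eq:F}
|F|\ge\frac{c_2km^2}{3n}\qquad\text{and}\qquad |F|\ge6400hv.
\end{equation}

If at least $kp/3$ arcs leave $P$, take $P'=P$ and $v=n$. Let $F$ consist of at least $km/3$ such arcs with tails in one block.

Otherwise there are distinct blocks $X,Y$ with at least $\frac{kp}{3}\cdot\frac{m^2}{p^2}\ge\frac{km^2}{3n}$ arcs from $X$ to $Y$. These arcs cover at most $v=4m$ vertices, so Lemma \ref{lem:free} applies. Obtain $P'$ by replacing $X,Y$ with $X',Y'$, and let $F$ consist of the arcs provided by that lemma.

In both cases \eqref{eq:F} holds, the second inequality because $km^2\ge C_1^2n^2$. The tails of $F$ lie on at most two subpaths of $P'$, with at most $4m$ vertices in total. Lemma \ref{lem:many} now gives $4h$ independent star pieces on $P'$, each with at least $M$ leaves and at most $r$ vertices on its path, where
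$$
M=\frac{c_2m^2}{1536hn},\qquad r=\frac mh .
$$
Since $C_0r/M=C'n/m\le h$, Lemma \ref{lem:interval} applies to the $h$ pieces that we keep. We have $|U|\le2m$, and for large $C_1$,
$$
c_3hM\ge\frac{c_2c_3C_1^2}{1536}\cdot\frac nk\ge q+1,\qquad hq\le\frac{1202C'n^2}{km}\le m. \qedhere
$$
\end{proof}

\subsection*{Step 5}

\begin{lemma}\label{lem:step}
Let $P$ be a cycle of length $p\ge q$, and let $U$ be a vertex set such that $U\cap V(P)$ is the union of at most $p/q$ subpaths of $P$. Suppose that at least $kp/2$ arcs go from $V(P)\setminus U$ to $V(G)\setminus U$. Then there is a cycle of length $p-d$, for some even $d\in[2,2q]$, which contains these subpaths, avoids $U\setminus V(P)$, and misses at most $2d$ vertices of $P$.
\end{lemma}

\begin{proof}
Cut $V(P)\setminus U$ into at most $2p/q$ blocks, each a subpath with at most $q$ vertices. Number the vertices along $P$ so that each block is an interval.

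Suppose that at least $kp/4$ of the given arcs leave $P$. Then some block sends at least $kq/8>4n$ of them, so a vertex outside $V(P)\cup U$ has five neighbours in this block. Two of these are at an even distance of at least $4$, and we take the shortcut between them.

Otherwise $V(P)\setminus U$ spans at least $kp/8$ edges. Classify each such edge $ab$, with $a<b$, by the blocks and the parities of $a$ and of $b$. There are at most $16p^2/q^2$ classes, so one class has at least $kq^2/(128n)>4q$ edges, on at most $2q$ vertices. It is therefore not outerplanar, and contains edges $ab$ and $a'b'$ with $a<a'<b<b'$. Replace the part of $P$ from $a$ to $b'$ by the path that takes the edge $ab$, walks backwards to $a'$, and takes the edge $a'b'$. This shortens $P$ by the even number $d=(a'-a)+(b'-b)-2\in[2,2q]$. It drops exactly $d$ vertices, and removes only edges that lie inside blocks.
\end{proof}

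\section{Proof of Theorem \ref{thm:main}}\label{sec:main}

Since $m\le2C_1n/\sqrt k$, it suffices to find a cycle of length $\ell$ whenever $\ell\equiv L\pmod2$ and
$$
100C_2m\le\ell\le L-100C_2m.
$$

Start with a cycle of length $L$, and apply Lemma \ref{lem:step} repeatedly with $U=\emptyset$. As $q\le m$, we reach a cycle $P$ whose length $p$ satisfies $p\equiv\ell\pmod2$ and
$$
\ell+(C_2+4)m\le p\le\ell+(C_2+6)m.
$$
Apply Lemma \ref{lem:gadget} to $P$. We obtain a cycle $P'$ and independent pieces on it, with vertex set $U$, whose sum of gains contains even integers $x,x+2,\dots,x+2q$. These have absolute value at most $|U|\le C_2m$. In particular $|P'|\ge\ell+C_2m\ge\ell+x+2q$.

Starting from $P'$, apply Lemma \ref{lem:step} with this set $U$ for as long as the current cycle is longer than $\ell+x+2q$. We check its hypotheses. The current length lies between $\ell-C_2m\ge m$ and $p$, and the cycle meets $U$ in the at most $m/q$ paths of the pieces. The total decrease in length so far is at most $(2C_2+6)m$, so the cycle misses at most $4m+2(2C_2+6)m$ vertices of $P$. Hence the number of arcs that start on it and have no end in $U$ is at least
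$$
kp-\frac{kp}{4}-k(5C_2+16)m\ge\frac{kp}{2},
$$
as required.

The process ends with a cycle $P^*$ on which the pieces are still independent. The number $|P^*|-\ell$ is even and lies in $[x,x+2q]$, so it is a sum of gains, one from each piece. Rerouting the pieces accordingly turns $P^*$ into a cycle of length $\ell$. \qed

\begin{proof}[Proof of Corollary \ref{cor:JL}]
Theorem \ref{thm:main} with $L=n$ gives $n/2-O(n/\sqrt k)$ cycle lengths of the same parity as $n$.

If $n$ is even and $G$ is not bipartite, some chord joins two vertices at an even distance on the Hamilton cycle. It creates two odd cycles, one of which is longer than $n/2$. Applying Theorem \ref{thm:main} to that cycle gives a further $n/4-O(n/\sqrt k)$ odd lengths.

Finally, let $n$ be even and $2\le k\le n/2$. Take two copies of $\mathbb Z_{n/2}$, and join $i$ in the first copy to $i,\dots,i+k-1$ in the second. This graph is $k$-regular, Hamiltonian and bipartite, so $s(n,k)<n/2$.
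\end{proof}

\end{document}
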